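\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Sph{\mathbb S}
\newcommand\cH{\mathcal H}
\newcommand\cP{\mathcal P}
\newcommand\cG{\mathcal G}
\newcommand\II{\mathrm{II}}
\newcommand\ep{\varepsilon}
\DeclareMathOperator\MA{MA}
\DeclareMathOperator\ind{ind}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\im{Im}

\title{Phase shifts of convex obstacles: from equidistribution to tunnelling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The phase shifts of a smooth, positively curved obstacle in $\R^d$ are known to equidistribute in fixed sectors away from their accumulation point $1$, if the periodic billiard orbits have measure zero. Under the same hypotheses we give an asymptotic formula that is uniform over all sectors. At frequency $k$, equidistribution persists down to distance $e^{-o(k)}$ from $1$ and no further. The number of phase shifts at distance more than $e^{-2\alpha k}$ from $1$ is asymptotic to $(k/2\pi)^{d-1}V(\alpha)$, where $V$ is a weighted Monge--Amp\`ere capacity. This second law holds for every convex obstacle, with no smoothness or dynamical assumption, outside a set of frequencies of density zero. We also find the optimal decay at $1$ for test functions in the equidistribution theorem.
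\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded open convex set with closure $K$ and boundary $\Gamma$. Put $m=d-1$ and $\Sph=\Sph^{d-1}$. An incident wave $\int_\Sph e^{ikx\cdot\omega}g(\omega)\,d\omega$ with smooth density $g$ gives rise to a solution of $(\Delta+k^2)u=0$ outside $K$ that vanishes on $\Gamma$. With $\hat x=x/|x|$, it behaves at infinity like
\[
u(x)=\Big(\frac{2\pi}{k|x|}\Big)^{m/2}\Big(e^{i\pi m/4-ik|x|}g(-\hat x)+e^{-i\pi m/4+ik|x|}(S(k)g)(\hat x)\Big)+O(|x|^{-(d+1)/2}).
\]
The scattering matrix $S(k)$ so defined is unitary on $L^2(\Sph)$, and $S(k)-I$ is compact. We write its eigenvalues other than $1$, the phase shifts, as $e^{i\beta_{k,n}}$ with $0<\beta_{k,n}<2\pi$, and count them with multiplicity:
\[
N_k(\phi_0,\phi_1)=\#\{n:\phi_0<\beta_{k,n}<\phi_1\}.
\]
Let $\omega_m$ be the volume of the unit ball of $\R^m$ and $|\Gamma|$ the area of $\Gamma$. Gell-Redman and Ingremeau \cite[Theorem 1.1]{GI} work under the hypothesis
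\begin{equation}\tag{H}\label{H}
\begin{gathered}\Gamma\text{ is smooth with positive curvature, and the periodic points}\\ \text{of the interior billiard map have measure zero.}\end{gathered}
\end{equation}
They prove that, for continuous $f$ vanishing near $1$,
\begin{equation}\label{GI1}
\lim_{k\to\infty}\Big(\frac{2\pi}k\Big)^m\sum_nf(e^{i\beta_{k,n}})=\frac{\omega_m|\Gamma|}{2\pi}\int_0^{2\pi}f(e^{i\theta})\,d\theta .
\end{equation}
Equivalently, for fixed $0<\phi_0<\phi_1<2\pi$,
\begin{equation}\label{GI2}
\Big(\frac{2\pi}k\Big)^mN_k(\phi_0,\phi_1)=\frac{\phi_1-\phi_0}{2\pi}\,\omega_m|\Gamma|+o(1).
\end{equation}
For each $k$, all but finitely many phase shifts lie outside such a sector. Our purpose is to describe all of them.

The answer involves complex directions of propagation. Let $h(y)=\max_{x\in K}x\cdot y$, and set
\[
X=\{\zeta\in\C^d:\zeta\cdot\zeta=1\}\supset\Sph,\qquad H(\zeta)=h(\im\zeta).
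\]
For a locally bounded plurisubharmonic (psh) function $u$ on $X$, let $\MA(u)=(2i\partial\bar\partial u)^m/m!$ be its Monge--Amp\`ere measure. For $\alpha\ge0$ define
\begin{equation}\label{defV}
u_\alpha=\sup\{u\text{ psh on }X:\ u\le H\text{ on }X,\ u\le-\alpha\text{ on }\Sph\},\qquad V(\alpha)=\MA(u_\alpha)(\Sph).
\end{equation}
We shall see that $V$ is continuous and strictly increasing, with $V(0)=\omega_m|\Gamma|$.

\begin{theorem}\label{th1}
Assume \eqref{H}. As $k\to\infty$, uniformly in $0\le\phi_0<\phi_1<2\pi$,
\[
\Big(\frac{2\pi}k\Big)^mN_k(\phi_0,\phi_1)=\frac{\phi_1-\phi_0}{2\pi}\,\omega_m|\Gamma|+V(\alpha_1)-V(\alpha_0)+o\big(V(\alpha_1)\big),\qquad
\alpha_j=\frac1{2k}\log_+\frac1{2\pi-\phi_j}.
\]
In particular, if $\phi_0$ is fixed and $\phi_1$ depends on $k$, then \eqref{GI2} holds if and only if $2\pi-\phi_1\ge e^{-o(k)}$.
\end{theorem}

The new part of this formula needs neither smoothness nor information on the billiard. Let $k_j^2$ be the Dirichlet eigenvalues of $\Omega$, and put
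\[
M(k)=\#\{j:|k_j-k|\le k^{-1/3}\}.
\]
Weyl's law gives $\int_1^\Lambda M(k)\,dk=O(\Lambda^{d-1/3})$. Hence $M(k)\le k^{m-1/6}$ outside a set of frequencies whose measure in $[1,\Lambda]$ is $O(\Lambda^{5/6})$.

\begin{theorem}\label{th2}
There is $\nu=\nu(d)$ such that, for every bounded open convex $\Omega$, as $k\to\infty$ and uniformly in $0<\ep\le k^{-\nu}$,
\begin{align*}
N_k(0,\ep)&=o(k^m)+O(M(k)),\\
N_k(0,2\pi-\ep)&=(1+o(1))\Big(\frac k{2\pi}\Big)^mV\Big(\frac1{2k}\log\frac1\ep\Big)+O(M(k)).
\end{align*}
\end{theorem}

The next result describes $V$. We write $\II$ for the second fundamental form of $\Gamma$, and $S\Gamma$ for its unit tangent bundle with the Liouville measure, of total mass $m\omega_m|\Gamma|$.

\begin{theorem}\label{th3}
For every bounded open convex $\Omega$, the function $V$ is continuous and strictly increasing on $[0,\infty)$, with
\[
V(0)=\omega_m|\Gamma|,\qquad V(\alpha)\sim\frac{2(2\pi)^m}{m!}\Big(\frac\alpha{\log\alpha}\Big)^m\quad(\alpha\to\infty).
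\]
If $\Gamma$ is smooth with positive curvature, then
\begin{equation}\label{small}
V(\alpha)=\omega_m|\Gamma|+\frac{(3\alpha)^{2/3}}2\int_{S\Gamma}\II(\omega,\omega)^{2/3}+o(\alpha^{2/3})\qquad(\alpha\to0).
\end{equation}
For a ball of radius $R$, $V(\alpha)=\omega_m|\Gamma|\cosh^m\rho_\alpha$, where $R(\rho_\alpha\cosh\rho_\alpha-\sinh\rho_\alpha)=\alpha$.
\end{theorem}

As an application, \eqref{GI1} extends to every test function with a monotone majorant for which the series converges.

\begin{corollary}\label{cor}
Assume \eqref{H}. Let $w$ be continuous and nondecreasing on $[0,1]$, with $w(0)=0$. If
\begin{equation}\label{dini}
\int_2^\infty w(e^{-s})\frac{s^{d-2}}{(\log s)^{d-1}}\,ds<\infty,
\end{equation}
then \eqref{GI1} holds for every continuous $f$ with $|f(e^{-i\ep})|\le w(\ep)$ for $0\le\ep\le1$. If \eqref{dini} fails, then $\sum_{\beta_{k,n}>2\pi-1}w(2\pi-\beta_{k,n})=\infty$ for all large $k$.
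\end{corollary}

We do not remove \eqref{H} from Theorem \ref{th1}. It enters only through \eqref{GI2} and Ivrii's two-term Weyl law \cite{Iv}. The preprint \cite{Pl} announces that its dynamical part always holds when $d=2$; nothing below depends on this.

\subsubsection*{Relation to other works}
The closest work is \cite{GI}. Equidistribution for compactly supported potentials was proved in \cite{DGHH} for radial potentials, in \cite{GHZ} without trapping, and in \cite{In} with trapping. The paper \cite{DGHH} also shows, by separation of variables, that the non-interacting phase shifts are very close to $1$, and \cite{In} admits test functions with logarithmic decay at $1$. For non-radial obstacles, the results near $1$ that we know of are bounds, such as \cite[(2.3)]{Ch}; see also \cite{KSZ} for the singular values of the Herglotz operator.

Several ideas are borrowed. The index formula of Section \ref{s3} is a form of the boundary-integral description of $S(k)$ used by Eckmann and Pillet \cite{EP} and Kirsch \cite{Ki}. The link between far fields and Paley--Wiener growth is that of Kusiak and Sylvester \cite{KS}. Lemma \ref{szego} is the moment computation of Bulger and Pushnitski \cite{BP}. That capacities govern exponentially small singular values of restriction operators is the theme of Zakharyuta's conjecture, solved in \cite{Ni,BN}. Our main external tool is a theorem of Berman and Boucksom \cite{BB}, from which we extract a counting function in the manner of Chen and Maclean \cite{CM}.

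\subsubsection*{Organisation of the paper}
Section \ref{s2} treats the geometry of $X$ and proves Theorem \ref{th3}. Section \ref{s3} expresses $N_k$ as the index of a quadratic form. Section \ref{s4} computes the singular values of the far-field map. Theorem \ref{th2} is proved in Section \ref{s5}, and Theorem \ref{th1} and its corollary in Section \ref{s6}. The appendix states the facts (P1)--(P5) of pluripotential theory that we use, and the theorem of \cite{BB}.

\section{Complex directions and the function $V$}\label{s2}

A translation of $\Omega$ conjugates $S(k)$ by a unitary operator. It adds to $H$ and $u_\alpha$ a pluriharmonic function vanishing on $\Sph$. So we assume $B(0,r)\subset K\subset B(0,R)$ with $r>0$.

For $\zeta=\xi+iy\in X$ we have $\xi\perp y$ and $|\xi|^2=1+|y|^2$. Define $\rho\ge0$ by $\sinh\rho=|y|$. Then $|\zeta|\le e^\rho$ and $r\sinh\rho\le H\le R\sinh\rho$. Let $\cP_n$ be the space of restrictions to $X$ of polynomials of degree at most $n$, so that $\dim\cP_n\sim2n^m/m!$.

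Every point of $X$ lies on a curve $z\mapsto\omega\cos z+\theta\sin z$ with $\omega,\theta$ orthonormal, and on this curve $\rho=|\im z|$. The maximum principle on these cylinders gives
\begin{equation}\label{BW}
|p|\le e^{n\rho}\max_\Sph|p|\qquad(p\in\cP_n).
\end{equation}
For psh $u$ and $C_\alpha=\alpha+R\sinh1$, it also gives
\begin{equation}\label{collar}
u\le-\alpha\text{ on }\Sph,\quad u\le H\text{ on }\{\rho=1\}\quad\Longrightarrow\quad u\le-\alpha+C_\alpha\rho\text{ on }\{\rho\le1\}.
\end{equation}
By \eqref{BW}, $\rho=\sup_{\omega,\theta}\log|\zeta\cdot(\omega-i\theta)|$, so $\rho$ is psh. By \eqref{collar}, the upper semicontinuous regularisation of $u_\alpha$ competes in \eqref{defV}, so $u_\alpha$ is psh. Clearly $H-\alpha\le u_\alpha\le H$, and $u_\alpha=-\alpha$ on $\Sph$.

\begin{lemma}\label{comp}
Let $v,v'$ be bounded psh functions near $\Sph$ that vanish on $\Sph$, with $c\rho\le v\le v'$ for some $c>0$. Then $\MA(v)(\Sph)\le\MA(v')(\Sph)$.
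\end{lemma}
\begin{proof}
For $0<\lambda<1$, the set $\{v'<\lambda v+\ep\}$ contains $\Sph$ and lies in $\{(1-\lambda)c\rho<\ep\}$. Apply (P2), let $\ep\to0$, and then let $\lambda\to1$.
\end{proof}

Suppose for the moment that $\Gamma$ is smooth with positive curvature. For $\zeta\in X\setminus\Sph$, let $x=\nabla h(y)$ be the point of $\Gamma$ with outer normal $\theta=y/|y|$, and let $\omega=\xi/|\xi|$. Then $\zeta\mapsto(x,\xi)$ is a diffeomorphism onto $\{(x,\xi)\in T\Gamma:|\xi|>1\}$. Thus points of $X\setminus\Sph$ are the wave vectors of evanescent waves along $\Gamma$. For a smooth function $\tau>0$ on $S\Gamma$, put
\[
D_\tau=\Sph\cup\{0<|y|<\tau(x,\omega)\},\qquad W(\tau)=\frac1m\int_{S\Gamma}(1+\tau^2)^{m/2}.
\]

\begin{lemma}\label{phasevol}
We have $\MA(H)(D_\tau)=W(\tau)$. If $D_\tau\subset\{u_\alpha<H\}\subset D_{\tau'}$, then $W(\tau)\le V(\alpha)\le W(\tau')$.
\end{lemma}
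\begin{proof}
With $d^c=i(\bar\partial-\partial)$ we have $d^cH=-x\cdot d\xi=\xi\cdot dx-d(x\cdot\xi)$ off $\Sph$. So $dd^cH$ is the canonical symplectic form of $T\Gamma\simeq T^*\Gamma$. By (P5) and Stokes' theorem on $T\Gamma$, $\MA(H)(D_\tau)$ is the volume of $\{|\xi|^2<1+\tau^2\}\subset T\Gamma$, which is $W(\tau)$.

For $b>1$ we have $u_\alpha=H$ near $\partial D_{b\tau'}$, so $\MA(u_\alpha)(D_{b\tau'})=W(b\tau')$ by (P5). Letting $b\to1$ gives the upper bound. By (P3) and (P4), the restriction of $\MA(u_\alpha)$ to $X\setminus\Sph$ is carried by $\{u_\alpha=H\}$, and is at most $\MA(H)$ there. Hence $V(\alpha)\ge W(b\tau')-\MA(H)(D_{b\tau'}\setminus D_\tau)=W(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
\emph{Positively curved obstacles.} Letting $\tau\to0$ in Lemma \ref{phasevol} gives $V(0)=\omega_m|\Gamma|$. Put $s=|y|$, $\kappa=\II_x(\omega,\omega)$ and $\tau_*=(3\alpha\kappa)^{1/3}$. Let $\Psi(a)=1-\frac32a+\frac12a^3$ on $[0,1]$ and $\Psi=0$ on $[1,\infty)$; this is a $C^{1,1}$ function. For fixed $b>0$ consider
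\[
v_b=H-\alpha\Psi\Big(\frac s{b\tau_*}\Big),\qquad\text{so that}\quad v_b=H-\alpha+\frac{3\alpha}{2b\tau_*}s-\frac{s^3}{6b^3\kappa}\quad\text{on }D_{b\tau_*}\setminus\Sph .
\]
We compute the Levi form $\mathcal Lv_b(w)=4\sum\partial_j\bar\partial_lv_b\,w_j\bar w_l$ on this set. Write a tangent vector to $X$ as $w=w_0\theta+w'$ with $w'\cdot\theta=0$. Tangency means $w'\cdot\xi+isw_0=0$. Therefore $s|w_0|^2$ and $|w_0||w'|$ are $O(Q)$, where
\[
Q=\mathcal LH(w)=s^{-1}\II^{-1}(w',\bar w').
\]
Extend $\kappa$ off $X$ as a smooth function of $(\xi,y/|y|)$. Let $f$ be such a function multiplied by $s^j$. Then $\mathcal Lf$ is given by the matrix $f_{yy}+f_{\xi\xi}$ plus an antisymmetric matrix of size $O(s^{j-1})$. By homogeneity in $y$, $\mathcal Lf=O(Q)$ if $j=1$, and $\mathcal Lf=6s^{-2}f|w_0|^2+O(sQ)$ if $j=3$. Hence
\[
\mathcal Lv_b(w)=Q-\frac{s|w_0|^2}{b^3\kappa}+O(\alpha^{1/3}Q).
\]
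By Cauchy--Schwarz and tangency, $s|w_0|^2\le(1+s^2)\kappa Q$, with equality for $w'=\II\,\xi$.

If $b>1$ and $\alpha$ is small, it follows that $v_b$ is psh off $\Sph$. It is continuous and attains its minimum $-\alpha$ at every point of $\Sph$, so it is psh on $X$. Thus $v_b\le u_\alpha$, and $\{u_\alpha<H\}\subset D_{b\tau_*}$.

If $b<1$ and $\alpha$ is small, then $\mathcal Lv_b$ has a negative direction at each point of $D_{b\tau_*}\setminus\Sph$. So $u_\alpha-v_b$ has no local maximum there, and it is $\le0$ elsewhere. Thus $u_\alpha\le v_b$, and $D_{b\tau_*}\subset\{u_\alpha<H\}$. Lemma \ref{phasevol} now gives \eqref{small}.

\emph{Balls.} The envelope is rotation invariant, and a function of $\rho$ is psh exactly when it is convex and nondecreasing. So the graph of $u_\alpha$ follows the tangent from $(0,-\alpha)$ to the graph of $R\sinh\rho$ up to the point of tangency $\rho_\alpha$, and $u_\alpha=H$ beyond it. Lemma \ref{phasevol} gives the stated formula. As $\alpha\to\infty$ we have $R\cosh\rho_\alpha\sim\alpha/\log\alpha$. Since $\omega_m|\Sph|=2(2\pi)^m/m!$, the asymptotics at infinity follow for balls.

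\emph{General obstacles.} By Lemma \ref{comp}, applied to the functions $u_\alpha+\alpha$, the value $V(\alpha)$ is nondecreasing in $\Omega$ and in $\alpha$. Comparison with two balls gives the asymptotics at infinity. Since $V_{\lambda\Omega}(\lambda\alpha)=\lambda^mV_\Omega(\alpha)$, we also get
\begin{equation}\label{doubling}
V(\alpha)\le V(\lambda\alpha)\le\lambda^mV(\alpha)\qquad(\lambda\ge1).
\end{equation}
So $V$ is continuous on $(0,\infty)$. For $\lambda>1$ choose a smooth, positively curved $\Omega_1$ with $\Omega_1\subset\Omega\subset\lambda\Omega_1$. The numbers $V(0)$, $V(0+)$ and $\omega_m|\Gamma|$ all lie between $\omega_m|\partial\Omega_1|$ and $\lambda^m\omega_m|\partial\Omega_1|$, so they are equal.

Finally let $\alpha<\alpha'$. Choose $C>\alpha'$ with $2C_\alpha\rho-C\le H$ on $X$, and put $\lambda=(\alpha'-\alpha)/(C-\alpha)\in(0,1)$. The function $(1-\lambda)u_\alpha+\lambda(2C_\alpha\rho-C)$ competes for $u_{\alpha'}$. By \eqref{collar}, $u_{\alpha'}+\alpha'\ge(1+\lambda)(u_\alpha+\alpha)$ near $\Sph$. Hence $V(\alpha')\ge(1+\lambda)^mV(\alpha)>V(\alpha)$.
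\end{proof}

\section{Tools for the proof of Theorem \ref{th2}}\label{s3}

From now on $k$ is large, and the exponent in an expression $k^{\pm C}$ depends only on $d$. For compact $E\subset2K$, let $\cH(E)$ be the Hilbert space of distributions $\sigma$ supported in $E$ with finite norm
\[
\|\sigma\|^2=(2\pi)^{-d}\int\frac{|\hat\sigma(\xi)|^2}{1+|\xi|^2}\,d\xi,\qquad \hat\sigma(\xi)=\int e^{-ix\cdot\xi}\sigma(x)\,dx .
\]
Pairing $\sigma$ with a plane wave cut off at distance $(1+k|\zeta|)^{-1}$ from $K$ gives
\begin{equation}\label{PW}
|\hat\sigma(k\zeta)|\le C(1+k|\zeta|)e^{kh(\im\zeta)}\|\sigma\|\qquad(\sigma\in\cH(K),\ \zeta\in\C^d).
\end{equation}
The far-field map $T:\cH(E)\to L^2(\Sph)$ is $T\sigma(\omega)=\hat\sigma(k\omega)$. Let $n(s;E)$ be the number of its singular values greater than $s$. This is the largest dimension of a subspace on which $\|T\sigma\|>s\|\sigma\|$ for $\sigma\ne0$.

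\subsection{An index formula for the counting function}
Put $c_k=k^{d-2}/(4(2\pi)^m)$, and define Hermitian forms on $\cH(E)$ by
\[
\cG(\sigma)=(2\pi)^{-d}\,\mathrm{p.v.}\!\int\frac{|\hat\sigma(\xi)|^2}{|\xi|^2-k^2}\,d\xi,\qquad q_t(\sigma)=\cG(\sigma)+tc_k\|T\sigma\|^2\quad(t\in\R).
\]
On $\{|\xi|\le2k\}$ we have $|\hat\sigma|+|\nabla\hat\sigma|\le Ck\|\sigma\|$. Therefore
\begin{equation}\label{Gbound}
|\cG(\sigma,\sigma')|\le k^C\|\sigma\|\,\|\sigma'\|.
\end{equation}
Let $\ind(t;E)$ be the largest dimension of a subspace of $\cH(E)$ on which $q_t$ is negative definite.

\begin{lemma}\label{index}
For $0<\phi<2\pi$ we have $N_k(0,\phi)=\ind(\cot(\phi/2);\Gamma)$.
\end{lemma}
\begin{proof}
Let $G$ be the outgoing fundamental solution of $P=-\Delta-k^2$. Let $B$ be the operator on $\cH(\Gamma)$ associated with the form $\langle G*\sigma,\sigma'\rangle$. Since $\hat G=(|\xi|^2-k^2-i0)^{-1}$, we have $B=\cG+ic_kT^*T$, and $B-I$ is compact.

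If $B\sigma=0$ or $B^*\sigma=0$, taking imaginary parts gives $T\sigma=0$. Conversely, if $T\sigma=0$, then $G*\sigma=0$ outside $K$ by Rellich's lemma, so $B\sigma=B^*\sigma=0$. Thus $Z=\ker T=\ker B=\ker B^*$ lies in the radical of $q_t$. Moreover $B$ is invertible on $Z^\perp$, and the range of $T^*$ is dense in $Z^\perp$.

For $g\in L^2(\Sph)$ put $\sigma=B^{-1}T^*g\in Z^\perp$. Then $\int_\Sph e^{ikx\cdot\omega}g\,d\omega-G*\sigma$ vanishes on $\Gamma$. The far-field expansion of $G$ gives
\[
S(k)g=g-2ic_kT\sigma .
\]
Let $(g_n)$ be an orthonormal eigenbasis of $S(k)$. The corresponding $\sigma_n$ span a dense subspace of $Z^\perp$. If the eigenvalue of $g_n$ is $1$, then $T\sigma_n=0$, so $\sigma_n=0$. If it is $e^{i\beta_n}\neq1$, put $t_n=\cot(\beta_n/2)$. Then $g_n=(i-t_n)c_kT\sigma_n$, and the equation $B\sigma_n=T^*g_n$ becomes $q_{t_n}(\sigma_n,\cdot)=0$. Hence
\[
q_t(\sigma_n,\sigma_l)=(t-t_n)c_k\langle T\sigma_n,T\sigma_l\rangle .
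\]
This matrix is diagonal. For $t=\cot(\phi/2)$, its negative entries are those with $\beta_n<\phi$. The index of a bounded form can be computed on a dense subspace, so the lemma follows.
\end{proof}

\subsection{Sweeping sources to a boundary}

\begin{lemma}\label{sweep}
Let $D$ be open, with $\Omega\subset D\subset(1+k^{-3/2})\Omega$. For all $s>0$ and $t\in\R$,
\[
n(s;\partial D)\ge n(k^4s;K)-M(k),\qquad \ind(t;\Gamma)\le\ind(t;\partial D)+M(k).
\]
\end{lemma}
\begin{proof}
For compactly supported $w\in H^1$ we have $TPw=0$ and $q_t(Pw,\sigma)=\langle w,\sigma\rangle$. In particular $PH^1_0(D)$ is $q_t$-orthogonal to $\cH(\partial D)$.

Let $e_j'$ be orthonormal Dirichlet eigenfunctions of $D$, with eigenvalues $k_j'^2$. Domain monotonicity gives $k_j/(1+k^{-3/2})\le k_j'\le k_j$. So $J=\{j:|k_j'-k|<k^{-1/2}\}$ has at most $M(k)$ elements. If $\sigma\in\cH(K)$ annihilates $e_j'$ for all $j\in J$, put
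\[
w=\sum_{j\notin J}\frac{\langle\sigma,e_j'\rangle}{k_j'^2-k^2}\,e_j'\in H_0^1(D),\qquad\sigma'=\sigma-Pw .
\]
Then $\sigma'\in\cH(\partial D)$ and $T\sigma'=T\sigma$. Also $\|w\|_{H^1}\le Ck^{3/2}\|\sigma\|$, so $\|\sigma'\|\le k^4\|\sigma\|$. This proves the first inequality.

For the second, let $F\subset\cH(\Gamma)$ be a negative subspace for $q_t$. Add to it the span of the $Pe_j$, where $e_j$ runs over the Dirichlet eigenfunctions of $\Omega$ with $k_j<k$. This gives a negative subspace of $\cH(K)$ of dimension $\dim F+\#\{k_j<k\}$. Now impose $\langle\sigma,e_j'\rangle=0$ whenever $k_j'<k+k^{-1/2}$. These are at most $\#\{k_j<k\}+M(k)$ conditions. For the remaining $\sigma\ne0$,
\[
q_t(\sigma')=q_t(\sigma)-\sum_{k_j'\ge k+k^{-1/2}}\frac{|\langle\sigma,e_j'\rangle|^2}{k_j'^2-k^2}<0.\qedhere
\]
\end{proof}

\subsection{Sources with a prescribed far field}

\begin{lemma}\label{source}
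There is a linear map $p\mapsto\sigma_p\in\cH(K)$, defined on the polynomials on $X$, such that
\[
T\sigma_p=p|_\Sph,\qquad\|\sigma_p\|\le Ck^d\sup_X|p|e^{-(k-1)H}.
\]
The constant does not depend on the degree of $p$.
\end{lemma}
\begin{proof}
Extend $p$ to a polynomial on $\C^d$, linearly in $p$, and let $w=p(-i\nabla/k)G$. For a unit vector $e$ with $x\cdot e>0$, Weyl's plane wave expansion of $G$ gives
\[
w(x)=2ic_k\int_{e^\perp}e^{ikx\cdot\zeta}p(\zeta)\frac{d\xi'}{\sqrt{1-|\xi'|^2}},\qquad\zeta=\xi'+\sqrt{1-|\xi'|^2}\,e\in X .
\]
Here $\im\zeta=se$ with $s=(|\xi'|^2-1)_+^{1/2}$.

Suppose $|p|\le e^{(k-1)H}$. For $x\notin(1-\frac1{2k})K$, choose $e$ with $x\cdot e>(1-\frac1{2k})h(e)$. Then $|e^{ikx\cdot\zeta}p(\zeta)|\le e^{-rs/2}$. So $k|w(x)|+|\nabla w(x)|\le Ck^{d-1}$.

Take $\chi$ equal to $0$ near $(1-\frac1{2k})K$ and to $1$ outside $K$, with $\nabla^j\chi=O(k^j)$. Then $\sigma_p=P(\chi w)$ is supported in $K$ and is $O(k^d)$. It differs from $p(-i\nabla/k)\delta_0$ by $P$ applied to a compactly supported distribution. Hence $T\sigma_p=p$.
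\end{proof}

\section{The singular values of the far-field map}\label{s4}

Put $n_k(\alpha)=n(e^{-\alpha k};K)$ and $n_0=\omega_m|\Gamma|(k/2\pi)^m$.

\begin{proposition}\label{sv}
As $k\to\infty$, we have $n_k(\alpha)=(1+o(1))(k/2\pi)^mV(\alpha)$, uniformly in $\alpha\ge dk^{-1}\log k$.
\end{proposition}

We treat the two ends of this range first.

\begin{lemma}\label{szego}
We have $n(k^{-d};K)\ge(1-o(1))n_0$.
\end{lemma}
\begin{proof}
Let $\chi\in C^\infty(\R^d;[0,1])$ be positive exactly on $\Omega$. Let $A_k$ be the operator on $L^2(\Sph)$ with kernel $(k/2\pi)^m\hat\chi(k(\omega-\omega'))$. It is uniformly bounded by Schur's test. It equals $(k/2\pi)^mT_\chi T_\chi^*$, where $T_\chi f=T(\sqrt\chi f)$ for $f\in L^2(\R^d)$, and $\|\sqrt\chi f\|\le\|f\|_{L^2}$.

Put $a(\omega,\eta)=\int\chi(\eta+s\omega)\,ds$ for $\eta\in\omega^\perp$. The Fourier transform of $a(\omega,\cdot)$ is $\hat\chi|_{\omega^\perp}$. In the integral for $\Tr A_k^l$, rescale all the variables but one by the factor $k$ around the remaining one. Dominated convergence gives
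\[
(2\pi/k)^m\Tr A_k^l\to\int_\Sph\int_{\omega^\perp}a^l\,d\eta\,d\omega\qquad(l\ge1).
\]
By polynomial approximation, for $c>0$ the number of eigenvalues of $A_k$ above $c$ is at least $(k/2\pi)^m(|\{a>c\}|-o(1))$. This number is at most $n(k^{-d};K)$ for large $k$. Finally $|\{a>0\}|=\omega_m|\Gamma|$ by Cauchy's surface area formula.
\end{proof}

\begin{lemma}\label{large}
As $\alpha\to\infty$, we have $n_k(\alpha)\sim\frac2{m!}(k\alpha/\log\alpha)^m$, uniformly in large $k$.
\end{lemma}
\begin{proof}
Let $A\ge2$ and $n=\lfloor Ak\rfloor$. Apply \eqref{PW} and Cauchy's estimates on $\{|\zeta|\le A\}$. They show that $\hat\sigma(k\,\cdot)$ differs on $\Sph$ from its Taylor polynomial of degree $n$ by at most $e^{-kA(\log A-C)}\|\sigma\|$.

Conversely, let $p\in\cP_n$. We have $\max_\Sph|p|\le Cn^{m/2}\|p\|_{L^2(\Sph)}$ and $A\rho-\frac r2\sinh\rho\le A(\log A+C)$. So \eqref{BW} and Lemma \ref{source} give $\|\sigma_p\|\le e^{kA(\log A+C)}\|T\sigma_p\|$. After enlarging $C$,
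\[
n_k\big(A(\log A-C)\big)\le\dim\cP_n\le n_k\big(A(\log A+C)\big).\qedhere
\]
\end{proof}

For fixed $\alpha>0$ we use a polynomial model. Given $A,L\ge2$, put
\[
n=\lfloor Ak\rfloor,\qquad\|p\|_{k,L}=\max_{\rho\le L}|p|e^{-kH}.
\]
Let $n_k^{A,L}(\alpha)$ be the largest dimension of a subspace of $\cP_n$ on which $\|p\|_{L^2(\Sph)}>e^{-\alpha k}\|p\|_{k,L}$ for $p\ne0$. Let $u_\alpha^{A,L}$ be the regularised supremum of the psh functions $u$ on $X$ with
\[
u\le A\rho+O(1),\qquad u\le H\text{ on }\{\rho\le L\},\qquad u\le-\alpha\text{ on }\Sph .
\]
Put $V^{A,L}(\alpha)=\MA(u_\alpha^{A,L})(\Sph)$.

\begin{lemma}\label{model}
The function $V^{A,L}$ is continuous on $(0,\infty)$, and $(2\pi/k)^mn_k^{A,L}(\alpha)\to V^{A,L}(\alpha)$.
\end{lemma}
\begin{proof}
Let $\alpha$ range over a compact interval in $(0,\infty)$, and fix $\rho_0>0$ with $C_\alpha\rho_0<\alpha$ on this interval. Put $E=\Sph\cup\{\rho_0\le\rho\le L\}$. Define $\psi_\alpha\in C(E)$ to be $-\alpha/A$ on $\Sph$ and $H/A$ elsewhere. By \eqref{collar}, a psh function that is at most $A\psi_\alpha$ on $E$ is negative on $\{\rho\le\rho_0\}$. Hence the envelope of $\psi_\alpha$ in Theorem \ref{BBthm} is $u_\alpha^{A,L}/A$. For the same reason, the norm $\max_E|p|e^{-n\psi_\alpha}$ is comparable, uniformly in $k$, to
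\[
\max\Big(\|p\|_{k,L},\ e^{\alpha k}\max_\Sph|p|\Big).
\]

By John's theorem, $\|\cdot\|_{k,L}$ is within a factor $k^C$ of a Hermitian norm on $\cP_n$. Let $s_j$ be the singular values of the restriction to $L^2(\Sph)$ for this norm. Up to factors $k^C$, the norm displayed above is Hermitian, with eigenvalues $1+e^{2\alpha k}s_j^2$ relative to the first. Thus
\[
\log\operatorname{vol}\mathcal B_n(\psi_\alpha)=b_k-2\sum_j(\alpha k+\log s_j)_++O(\log k\,\dim\cP_n),
\]
where $b_k$ is independent of $\alpha$. Theorem \ref{BBthm} now gives
\[
\frac1{\dim\cP_n}\int_{\alpha'}^\alpha\#\{j:s_j>e^{-ak}\}\,da\longrightarrow A\big(\mathcal E(\psi_{\alpha'})-\mathcal E(\psi_\alpha)\big).
\]
The integrands are nondecreasing in $a$. The limit is differentiable in $\alpha$, with derivative $\frac12m!(2\pi A)^{-m}V^{A,L}(\alpha)$. So this derivative is continuous, and it is the pointwise limit of the normalised integrands. By continuity, factors $k^{\pm C}$ in the threshold do not affect the limit. Since $\dim\cP_n\sim2(Ak)^m/m!$, the lemma follows.
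\end{proof}

\begin{lemma}\label{approx}
For $\alpha>0$, we have $V^{A,L}(\alpha)\to V(\alpha)$ as $\min(A,L)\to\infty$.
\end{lemma}
\begin{proof}
The measures $\MA(u_\alpha^{A,L})$ are carried by $E$, so they vanish on the fixed collar $\{0<\rho<\rho_0\}$. By (P1), it suffices to show that $u_\alpha^{A,L}\to u_\alpha$ locally uniformly. Fix $0<\ep<1$.

Let $L$ be so large that $\ep H>\alpha$ on $\{\rho\ge L-1\}$, and let $u$ compete for $u_\alpha^{A,L}$. The function $\tilde u=\max(u,(1+\ep)H-\alpha)$ on $\{\rho<L\}$ extends to a psh function on $X$, equal to $(1+\ep)H-\alpha$ outside this set. Then $(\tilde u-\ep\alpha)/(1+\ep)$ competes for $u_\alpha$. Therefore
\[
u_\alpha^{A,L}\le(1+\ep)u_\alpha+\ep\alpha\quad\text{on }\{\rho<L\}.
\]

For the opposite bound, consider the Banach space of continuous functions on $X$ that are $o(e^H)$ at infinity, with norm $\sup|f|e^{-H}$. The map $x\mapsto e^{-ix\cdot\zeta}$ is real analytic from $\Omega$ into this space, because $|\zeta|\le1+2|y|$ on $X$. Its derivatives at $0$ are polynomials. So a functional that annihilates polynomials annihilates $e^{-ix\cdot\zeta}$ for all $x\in\Omega$. By Hahn--Banach, each of these exponentials is a limit of polynomials.

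Take any $L_1$ with $\ep H/2\ge2+\alpha$ on $\{\rho\ge L_1-1\}$. Choose finitely many $x_i\in\Omega$ whose convex hull contains $(1-\ep/2)K$. Choose polynomials $p_i$ with $|p_i|\le2e^H$ on $X$ and $|p_i|\ge\frac12e^{x_i\cdot y}$ on $\{\rho\le L_1\}$. Then $v=\max_i\log|p_i/2|$ satisfies $v\le H$ on $X$, and $v\ge(1-\ep/2)H-2$ on $\{\rho\le L_1\}$. Hence the function
\[
\max\big((1-\ep)u_\alpha-\ep\alpha,\ v-\alpha\big)\quad\text{on }\{\rho<L_1\},
\]
extended by $v-\alpha$, is psh on $X$. It competes for $u_\alpha^{A,L}$ for every $L$, as soon as $A\ge\max\deg p_i$. Then $u_\alpha^{A,L}\ge(1-\ep)u_\alpha-\ep\alpha$ on $\{\rho<L_1\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sv}]
First fix $0<\alpha''<\alpha<\alpha'$.

Given $L$, take $A\ge Re^{L+1}+\alpha+2$. Let $p$ be the Taylor polynomial of degree $n$ of $\hat\sigma(k\,\cdot)$, where $\sigma\in\cH(K)$. By \eqref{PW} and Cauchy's estimates on $\{|\zeta|\le e^{L+1}\}$,
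\[
|\hat\sigma(k\zeta)-p(\zeta)|\le e^{-(\alpha+1)k}\|\sigma\|\quad\text{on }\{\rho\le L\}.
\]
In particular $\|p\|_{k,L}\le C_Lk\|\sigma\|$. If $\|T\sigma\|>e^{-\alpha k}\|\sigma\|$, then $\|p\|_{L^2(\Sph)}>\frac12e^{-\alpha k}\|\sigma\|$. So $n_k(\alpha)\le n_k^{A,L}(\alpha')$ for large $k$.

Given $A$, take instead $L\ge A$ such that $A\rho\le H/2$ on $\{\rho\ge L\}$. By \eqref{BW}, we have $\sup_X|p|e^{-(k-1)H}\le C_L\|p\|_{k,L}$ for $p\in\cP_n$. Lemma \ref{source} then gives $n_k(\alpha)\ge n_k^{A,L}(\alpha'')$ for large $k$.

Let $k\to\infty$, then $\alpha',\alpha''\to\alpha$, and then $A,L\to\infty$. Lemmas \ref{model} and \ref{approx} give $(2\pi/k)^mn_k(\alpha)\to V(\alpha)$.

By monotonicity and the continuity of $V$, this convergence is locally uniform on $(0,\infty)$. Uniformity for small $\alpha$ follows from monotonicity, Lemma \ref{szego} and $V(0+)=\omega_m|\Gamma|$. Uniformity for large $\alpha$ follows from Lemma \ref{large} and Theorem \ref{th3}.
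\end{proof}

\section{Proof of Theorem \ref{th2}}\label{s5}

We shall show that $q_t$ is positive on almost all boundary sources once $t$ exceeds a fixed power of $k$. To avoid any regularity assumption, we first replace $\Gamma$ by a nearby boundary that is mostly flat. Put $\eta=k^{-19/20}$.

\begin{lemma}\label{flat}
There is an open set $\Omega'$ with $\Omega\subset\Omega'\subset(1+k^{-3/2})\Omega$, whose boundary $\Gamma'$ is covered by
\begin{enumerate}
\item at most $(1+o(1))|\Gamma|\eta^{-m}$ flat $m$-dimensional cubes $F_j$ of side $\eta$, such that the points of $\Gamma'$ within distance $\eta$ of $F_j$ lie in the hyperplane of $F_j$;
\item $O(k^{-1/10}\eta^{-m})$ balls of radius $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\ep=k^{-3/2}$ and $l=k^{-4/5}$. Let $\gamma$ be the gauge of $K$, that is, the convex function, homogeneous of degree one, with $K=\{\gamma\le1\}$. Take a grid of closed cubes of side $l$, and consider the cubes $Q$ that meet $\{1\le\gamma\le1+\ep\}$. Let $\gamma_Q\le\gamma$ be a linear function equal to $\gamma$ at the centre of $Q$.

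The function $\gamma-\gamma_Q$ is convex, nonnegative and zero at the centre. Its spherical mean $I(s)$ about the centre is therefore convex, and satisfies $I(s)\le sI'(s+)=Cs^{2-d}\Delta\gamma(\bar B_s)$. By subharmonicity,
\[
\sup_Q(\gamma-\gamma_Q)\le Cl^{2-d}\Delta\gamma(Q^*),
\]
where $Q^*$ is a concentric ball of radius $Cl$. By homogeneity, the measure $\Delta\gamma$ gives mass $O(l)$ to $\{|\gamma-1|\le Cl\}$. Call $Q$ good if $\gamma-\gamma_Q\le\ep$ on $Q$, and bad otherwise. There are then $O(l^{2-m}/\ep)$ bad cubes. Set
\[
\Omega'=\Omega\cup\bigcup_{Q\text{ good}}\{x\in\operatorname{int}Q:\gamma_Q(x)<1\}.
\]
Then $\Omega'\subset(1+\ep)\Omega$ and $\Gamma'\subset\{1\le\gamma\le1+\ep\}$. In the interior of a good cube, $\Gamma'$ coincides with the hyperplane $\{\gamma_Q=1\}$.

Tile this hyperplane by cubes of side $\eta$, and keep those that lie in $Q$ at distance more than $\eta$ from $\partial Q$. These are the $F_j$. The prisms of height $\eta$ erected over them, on the side $\gamma_Q>1$, have disjoint interiors. They lie outside $K$ and within distance $\eta+C\ep$ of it. Steiner's formula gives the bound in (1).

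The rest of $\Gamma'$ lies within $C\ep$ of $\Gamma$, and within $C\eta$ of a bad cube or of a wall of the grid. By averaging over translations, we may choose the grid so that the part of $\Gamma$ within $2C\eta$ of the walls has area $O(\eta/l)$. The part within $2C\eta$ of the bad cubes has area $O(l^2/\ep)$. Both areas are $O(k^{-1/10})$. Since $\Gamma$ is Lipschitz, a maximal $\eta$-separated subset of the rest of $\Gamma'$ has $O(k^{-1/10}\eta^{-m})$ points. This gives (2).
\end{proof}

\begin{lemma}\label{elliptic}
Fix $0<\delta<1/10$. There is a closed subspace $Y\subset\cH(\Gamma')$, of codimension at most $(1+C\delta)n_0$, on which
\[
\|T\sigma\|=O(k^{-\infty})\|\sigma\|,\qquad\cG(\sigma)\ge\tfrac12\|\sigma\|^2 .
\]
\end{lemma}
\begin{proof}
Take a smooth partition of unity $(\chi_j)$ near $\Gamma'$, with gradients bounded by a power of $k$, and subordinate to the $\delta\eta/2$-neighbourhoods of the sets in Lemma \ref{flat}. We define $Y$ by linear conditions on each $\chi_j\sigma$. Throughout the proof, $|\xi|\le(1+\delta)k$.

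For a cube $F_j$, the distribution $\chi_j\sigma$ is supported in the concentric flat cube $F'$ of side $(1+\delta)\eta$. Since it belongs to $H^{-1}$, it sees only the restriction of a test function to the hyperplane. Let $F''$ be the concentric cube of side $(1+2\delta)\eta$. We require $\chi_j\sigma$ to annihilate the Fourier modes $e^{i\lambda\cdot x'}$ of $F''$ with $|\lambda|\le(1+2\delta)k$. This is
\[
(1+o(1))(1+2\delta)^{2m}\omega_m(k\eta/2\pi)^m
\]
conditions. Multiply $e^{-ix\cdot\xi}$ by a cutoff at scale $\eta$ that equals $1$ near $F'$ and is supported inside $F''$. The Fourier coefficients of the product with $|\lambda|>(1+2\delta)k$ are $O((\eta|\lambda|)^{-\infty})$. Since $k\eta=k^{1/20}$, we get $\widehat{\chi_j\sigma}(\xi)=O(k^{-\infty})\|\sigma\|$.

For a ball, we require $\chi_j\sigma$ to annihilate all polynomials of degree at most $100k\eta$. This is $O((k\eta)^d)$ conditions. Taylor's formula at the centre of the ball gives the same bound on $\widehat{\chi_j\sigma}(\xi)$. The balls contribute $O(k^{m-1/20})$ conditions in all, so the codimension is as stated.

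Both arguments also apply to $x_ie^{-ix\cdot\xi}$. So on $Y$,
\[
|\hat\sigma(\xi)|+|\nabla\hat\sigma(\xi)|=O(k^{-\infty})\|\sigma\|\qquad(|\xi|\le(1+\delta)k).
\]
This bounds $T\sigma$. It also shows that this ball contributes only $O(k^{-\infty})\|\sigma\|^2$ to the integrals defining $\cG(\sigma)$ and $\|\sigma\|^2$. Outside the ball, $(|\xi|^2-k^2)^{-1}\ge(1+|\xi|^2)^{-1}$.
\end{proof}

\begin{proposition}\label{garding}
There is $\nu_0=\nu_0(d)$ such that, with $t_0=k^{\nu_0}$, we have $q_{t_0}(\sigma)\ge\frac1{16}\|\sigma\|^2$ on a subspace of $\cH(\Gamma')$ of codimension at most $o(k^m)+M(k)$.
\end{proposition}
\begin{proof}
By Lemmas \ref{sweep} and \ref{szego}, there is a subspace $F\subset\cH(\Gamma')$ of dimension at least $(1-o(1))n_0-M(k)$ on which $\|T\sigma\|\ge k^{-d-4}\|\sigma\|$. It meets $Y$ only at $0$. So $F\oplus Y$ has codimension at most $(C\delta+o(1))n_0+M(k)$.

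Let $\sigma=\sigma_F+\sigma_Y$, with $a=\|\sigma_F\|$ and $b=\|\sigma_Y\|$. By \eqref{Gbound} and Lemma \ref{elliptic},
\[
q_{t_0}(\sigma)\ge\tfrac12b^2-2k^Cab-k^Ca^2+t_0c_k\big(\tfrac12k^{-2d-8}a^2-O(k^{-\infty})b^2\big).
\]
If $\nu_0>2C+2d+8$, this is at least $\frac18(a^2+b^2)\ge\frac1{16}\|\sigma\|^2$ for large $k$. The exponent does not depend on $\delta$, so we may let $\delta$ tend slowly to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Take $\nu\ge\nu_0$ and put $\tau=\cot(\ep/2)$. Then $\tau\asymp1/\ep$ and $\tau\ge t_0$. Lemmas \ref{index} and \ref{sweep} and Proposition \ref{garding} give
\[
N_k(0,\ep)=\ind(\tau;\Gamma)\le\ind(t_0;\Gamma')+M(k)\le o(k^m)+2M(k).
\]

Next, $N_k(0,2\pi-\ep)=\ind(-\tau;\Gamma)$. By \eqref{Gbound}, the form $q_{-\tau}$ is negative wherever $\|T\sigma\|>k^C\ep^{1/2}\|\sigma\|$. Lemma \ref{sweep} with $D=\Omega$ therefore gives
\[
N_k(0,2\pi-\ep)\ge n(k^{C}\ep^{1/2};K)-M(k).
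\]
On the other hand, $q_{-\tau}=q_{t_0}-(t_0+\tau)c_k\|T\cdot\|^2$. So a vector in the subspace of Proposition \ref{garding} with $q_{-\tau}(\sigma)<0$ satisfies $\|T\sigma\|>k^{-C}\ep^{1/2}\|\sigma\|$. Using Lemma \ref{sweep} with $D=\Omega'$, we get
\[
N_k(0,2\pi-\ep)\le n\big(k^{-C}\ep^{1/2};(1+k^{-3/2})K\big)+o(k^m)+2M(k).
\]
A dilation turns the last count into a count for $K$ at frequency $(1+k^{-3/2})k$, and changes the threshold by a bounded factor.

Put $\alpha=\frac1{2k}\log\frac1\ep$. If $\nu$ is large enough, Proposition \ref{sv} applies to both counts, at parameters $(1+o(1))\alpha+O(k^{-1}\log k)$. By \eqref{doubling} and the continuity of $V$ at $0$, the value of $V$ at such a parameter is $(1+o(1))V(\alpha)$, uniformly in $\alpha$.
\end{proof}

\section{Proof of Theorem \ref{th1} and Corollary \ref{cor}}\label{s6}

\begin{proof}[Proof of Theorem \ref{th1}]
Under \eqref{H}, Ivrii's theorem \cite{Iv} gives $\#\{k_j<k\}=a_0k^d+a_1k^m+o(k^m)$ for some constants $a_0,a_1$. Hence $M(k)=o(k^m)$. Put $F_k(\phi)=(2\pi/k)^mN_k(0,\phi)$. It suffices to show that, uniformly in $0<\phi<2\pi$,
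\begin{equation}\label{final}
F_k(\phi)=\frac\phi{2\pi}V(0)+V(\alpha)-V(0)+o(V(\alpha)),\qquad\alpha=\frac1{2k}\log_+\frac1{2\pi-\phi}.
\end{equation}
Indeed, $(2\pi/k)^mN_k(\phi_0,\phi_1)=F_k(\phi_1)-F_k(\phi_0+)$, and the main term in \eqref{final} is continuous in $\phi$.

For $\phi\ge2\pi-k^{-\nu}$, \eqref{final} is Theorem \ref{th2}. In particular $F_k(2\pi-k^{-\nu})\to V(0)$. Now fix $\phi$ and a small $\delta>0$. We have
\[
(2\pi/k)^mN_k(\delta,\phi)\le F_k(\phi)\le F_k(2\pi-k^{-\nu})-(2\pi/k)^mN_k(\phi,2\pi-\delta).
\]
Apply \eqref{GI2} and let $\delta\to0$. This gives $F_k(\phi)\to\phi V(0)/2\pi$. By monotonicity, the convergence is uniform for $\phi\le2\pi-k^{-\nu}$. In that range $\alpha\to0$ uniformly, so \eqref{final} holds there too.

The last assertion of the theorem follows because $V$ is continuous and strictly increasing.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
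For $0<\delta\le e^{-2}$,
\begin{equation}\label{tail}
\sum_{\beta_{k,n}>2\pi-\delta}w(2\pi-\beta_{k,n})=\int_0^\delta N_k(2\pi-\delta,2\pi-\ep)\,dw(\ep).
\end{equation}
Put $s=\log(1/\ep)$. By Fubini's theorem, \eqref{dini} is equivalent to $\int_0^{e^{-2}}(s/\log s)^m\,dw(\ep)<\infty$.

By Theorems \ref{th1} and \ref{th3}, the integrand in \eqref{tail} is at most $Ck^mV(s)\le C'k^m(s/\log s)^m$ for all large $k$. So under \eqref{dini}, the sum \eqref{tail} divided by $k^m$ tends to $0$ with $\delta$, uniformly in large $k$. Also $\limsup_kk^{-m}N_k(0,\delta)=O(\delta)$. Cutting off $f$ near $1$ therefore reduces the first claim to \eqref{GI1} for functions vanishing near $1$.

For fixed large $k$, the same two theorems show that the integrand in \eqref{tail} is at least $c(k)(s/\log s)^m$ for small $\ep$, with $c(k)>0$. This proves the second claim.
\end{proof}

\appendix
\section{Facts from pluripotential theory}

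The following facts about locally bounded psh functions are standard; see \cite{BT,GZ}.
\begin{enumerate}
\item[(P1)] If $u_j\to u$ locally uniformly, then $\MA(u_j)\to\MA(u)$ weakly.
\item[(P2)] If $\{u<v\}$ is relatively compact in the domain of $u$ and $v$, then $\MA(v)(\{u<v\})\le\MA(u)(\{u<v\})$.
\item[(P3)] A psh envelope has no Monge--Amp\`ere mass on an open set where it lies strictly below a continuous obstacle. In particular $\MA(u_\alpha)=0$ on $\{u_\alpha<H\}\setminus\Sph$.
\item[(P4)] If $u\le v$, then $\MA(u)\le\MA(v)$ on $\{u=v\}$. This is a case of Demailly's inequality for $\MA(\max(u,v))$.
\item[(P5)] The mass $\MA(u)(D)$ of a relatively compact open set $D$ depends only on $u$ near $\partial D$. If $\partial D$ is smooth and $u$ is smooth near it, this mass is $\frac1{m!}\int_{\partial D}d^cu\wedge(dd^cu)^{m-1}$.
\end{enumerate}

The closure of $X$ in $\mathbb{CP}^d$ is a smooth quadric. On it, $\mathcal O(1)$ has volume $2$ and the sections of $\mathcal O(n)$ form $\cP_n$. In this case Theorems A and B of \cite{BB} read as follows.

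\begin{theorem}[Berman--Boucksom]\label{BBthm}
Let $E\subset X$ be compact and not pluripolar. For $\psi\in C(E)$, let
\[
\mathcal B_n(\psi)=\{p\in\cP_n:|p|\le e^{n\psi}\text{ on }E\}.
\]
Let $\psi_E$ be the regularised supremum of the psh functions $u$ with $u\le\rho+O(1)$ on $X$ and $u\le\psi$ on $E$. Then $\frac12m!(2\pi)^{-m}\MA(\psi_E)$ is a probability measure on $E$. It is the derivative at $\psi$ of a G\^ateaux differentiable function $\mathcal E$ on $C(E)$, and
\[
\lim_{n\to\infty}\frac1{2n\dim\cP_n}\log\frac{\operatorname{vol}\mathcal B_n(\psi)}{\operatorname{vol}\mathcal B_n(\psi')}=\mathcal E(\psi)-\mathcal E(\psi')\qquad(\psi,\psi'\in C(E)).
\]
\end{theorem}

\begin{thebibliography}{DGHH}
\bibitem[BB]{BB} R. Berman and S. Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. 181 (2010).
\bibitem[BN]{BN} O. Bandtlow and S. Nivoche, \emph{New solution of a problem of Kolmogorov on width asymptotics in holomorphic function spaces}, J. Eur. Math. Soc. 24 (2022).
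\bibitem[BP]{BP} D. Bulger and A. Pushnitski, \emph{The spectral density of the scattering matrix for high energies}, arXiv:1110.3710.
\bibitem[BT]{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).
\bibitem[Ch]{Ch} T. Christiansen, \emph{A sharp lower bound for a resonance-counting function in even dimensions}, Ann. Inst. Fourier 67 (2017).
\bibitem[CM]{CM} H. Chen and C. Maclean, \emph{Distribution of logarithmic spectra of the equilibrium energy}, Manuscripta Math. 146 (2015).
\bibitem[DGHH]{DGHH} K. Datchev, J. Gell-Redman, A. Hassell and P. Humphries, \emph{Approximation and equidistribution of phase shifts: spherical symmetry}, arXiv:1211.4959.
\bibitem[EP]{EP} J.-P. Eckmann and C.-A. Pillet, \emph{Spectral duality for planar billiards}, Comm. Math. Phys. 170 (1995).
\bibitem[GHZ]{GHZ} J. Gell-Redman, A. Hassell and S. Zelditch, \emph{Equidistribution of phase shifts in semiclassical potential scattering}, arXiv:1311.2353.
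\bibitem[GI]{GI} J. Gell-Redman and M. Ingremeau, \emph{Equidistribution of phase shifts in obstacle scattering}, Comm. Partial Differential Equations 44 (2019); arXiv:1704.00966.
\bibitem[GZ]{GZ} V. Guedj and A. Zeriahi, \emph{Degenerate Complex Monge--Amp\`ere Equations}, European Mathematical Society, 2017.
\bibitem[In]{In} M. Ingremeau, \emph{Equidistribution of phase shifts in trapped scattering}, arXiv:1602.00141.
\bibitem[Iv]{Iv} V. Ivrii, \emph{Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary}, Funct. Anal. Appl. 14 (1980).
\bibitem[Ki]{Ki} A. Kirsch, \emph{Characterization of the shape of a scattering obstacle using the spectral data of the far field operator}, Inverse Problems 14 (1998).
\bibitem[KS]{KS} S. Kusiak and J. Sylvester, \emph{The scattering support}, Comm. Pure Appl. Math. 56 (2003).
\bibitem[KSZ]{KSZ} P.-Z. Kow, M. Salo and S. Zou, \emph{Increasing resolution and instability for linear inverse scattering problems}, preprint (2024).
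\bibitem[Ni]{Ni} S. Nivoche, \emph{Proof of a conjecture of Zahariuta concerning a problem of Kolmogorov on the $\epsilon$-entropy}, Invent. Math. 158 (2004).
\bibitem[Pl]{Pl} \emph{Ivrii's conjecture and the two-term Weyl law in the plane}, preprint (2026), arXiv:2612.30032.
\end{thebibliography}

\end{document}
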